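# Sharp stability of the logarithmic Brunn–Minkowski and Minkowski inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a quantitative logarithmic Minkowski inequality for all centered convex bodies, in every dimension. The deficit controls the squared distance to the equality cases, multiplied by the squared distance of the factors of the reference body from direct sums. The constant depends only on the dimension, and both exponents are optimal. We also obtain sharp stability for the logarithmic Brunn–Minkowski inequality, an improved centro-affine spectral gap, and Hölder dependence on the data in the logarithmic Minkowski problem.

## 1. Introduction

Falah and Rotem [FR] solve the Minkowski problem for log-concave functions and show that the solution is continuous in the data. They name the logarithmic Brunn–Minkowski problem as a motivation for this theory. Here we use solutions of the functional Minkowski problem, in the form of moment potentials [CK], to settle the stability question for the logarithmic problem.

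Let n ≥ 2. A convex body is *centered* if its centroid is the origin. Put

$$[h]=\{x: x\cdot u\le h(u)\ \ \forall u\in S^{n-1}\},\qquad K_t=[h_K^{1-t}h_L^t],\qquad d\bar V_K=\frac{h_K\,dS_K}{n|K|}.$$

The logarithmic Brunn–Minkowski and Minkowski inequalities are

$$|K_\lambda|\ge|K|^{1-\lambda}|L|^\lambda,\qquad \int\log\frac{h_L}{h_K}\,d\bar V_K\ge\frac1n\log\frac{|L|}{|K|}.\tag{1.1}$$

**Previous results.** Böröczky, Lutwak, Yang and Zhang [BLYZ] conjectured (1.1) for origin-symmetric bodies and proved it in the plane. An OpenAI preprint [O] proved the conjecture using moment measures. Liu, Sun and Xiong [LSX] extended it to centered bodies. They also showed that equality holds exactly for *equality pairs*: K = ⊕K⁽ⁱ⁾ and L = ⊕aᵢK⁽ⁱ⁾, with aᵢ > 0 and centered K⁽ⁱ⁾ in complementary subspaces. Their equality theorem is qualitative.

For the classical Brunn–Minkowski inequality, stability with the sharp exponent 2 is due to Figalli, Maggi and Pratelli [FMP]. For (1.1), Böröczky and De [BD1, BD2] obtained stability for bodies sharing n independent hyperplane symmetries, with exponent 1/(95n) in an inclusion distance. There are also perturbative estimates near the ball; see [KM, DGL]. To my knowledge, no stability estimate was known for general origin-symmetric bodies in dimension n ≥ 3.

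**New results.** A body is *decomposable* if it is the sum of bodies in two complementary nonzero subspaces. Set

$$\kappa(K)=\inf\{|K\triangle Z|/|K| : Z\text{ decomposable}\}\in[0,1],$$

with κ = 1 for a segment. This affine invariant is positive exactly when K is indecomposable (see §2).

For centered K, fix a decomposition K = ⊕K⁽ⁱ⁾ into indecomposable factors K⁽ⁱ⁾ ⊂ Eᵢ. Let G be the group of maps acting by a positive scalar on each Eᵢ, and put

$$\kappa_*(K)=\min_i\kappa(K^{(i)})>0,\qquad \alpha(K,L)=\inf_{T\in G}\frac{|K\triangle TL|}{|K|}\le1 .$$

**Theorem 1.** There is cₙ > 0 such that all centered convex bodies K, L ⊂ ℝⁿ satisfy

$$\int\log\frac{h_L}{h_K}\,d\bar V_K-\frac1n\log\frac{|L|}{|K|}\ \ge\ c_n\,\kappa_*(K)^2\,\alpha(K,L)^2 .$$

**Theorem 2.** Let K, L be centered, with |K| = |L| = 1.

(a) For 0 < λ < 1,

$$\log|K_\lambda|\ge c_n\min(\lambda,1-\lambda)\,\kappa(K)^2\,|K\triangle L|^2 .$$

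(b) If R⁻¹K ⊂ L ⊂ RK, there is an equality pair (K′, L′) with

$$|K\triangle K'|+|L\triangle L'|\le C(n,R)\,(\log|K_{1/2}|)^{1/4}.$$

All the exponents in Theorems 1 and 2 are optimal in every dimension (§8). We do not optimize the dependence on n.

**Theorem 3.** If K is origin-symmetric of class C²₊ and f ∈ C²(Sⁿ⁻¹) is even, then

$$-\frac{d^2}{dt^2}\Big|_{t=0}\log\big|[h_Ke^{tf}]\big|\ \ge\ c_n\,\kappa(K)^2\operatorname{Var}_{\bar V_K}(f).$$

In the normalization of [HI], this says that the first nonconstant even centro-affine eigenvalue is at least n + cₙκ(K)², after changing cₙ. The bound n was conjectured in [KM] and follows from [O].

**Corollary 4.** If K, L are centered and lie between R⁻¹B and RB, where B is the unit ball, then

$$\alpha(K,L)\le C_nR\,\kappa_*(K)^{-1}\,W_1(\bar V_K,\bar V_L)^{1/2}.$$

Here W₁ is the Kantorovich distance.

**Method.** Section 3 rederives the tensor identity of [O]. We use the exponential tilt of [LSX] and, as they do, keep the remainder. That remainder is measured in a metric that degenerates at the boundary of the body. The new analytic ingredient is a set of boundary estimates for this metric that are independent of the number of facets (§4). They show that a small second variation forces the facet normals to be almost eigenvectors of one matrix, with a linear error bound (§5). Sections 6 and 7 convert this into geometry without losing the rate.

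## 2. The deficits

Call a body *R-bounded* if it lies between R⁻¹B and RB. Constants c, C > 0, including those in O(·), depend only on n and R. For standard convex geometry we refer to [S].

A body Z *splits along* a projection Π if Z = ΠZ + (I−Π)Z. If also 0 ∈ Z, then ΠZ ⊂ Z, so |Π| ≤ C when Z is R-bounded. Convergence of convex bodies in measure implies Hausdorff convergence. Passing to a limit of projections therefore shows that κ(K) = 0 only for decomposable K.

All our statements are linearly invariant, apart from Corollary 4. A centered K is in *standard position* if the Eᵢ are orthogonal and B ⊂ K ⊂ nB. This is achieved by making each factor isotropic and dilating it.

For 0 ∈ int L, following [LSX], put

$$v(L)=\min_{\xi\in\mathbb R^n}\int_Le^{\xi\cdot x}dx .$$

Then v(L) ≤ |L|, with equality for centered L, and v(TL) = |det T| v(L). For R-bounded L, the minimizer satisfies |ξ| ≤ C, and c ≤ v(L) ≤ C. Using each body's minimizer as a competitor for the other gives

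$$c|L'\setminus L|\le v(L')-v(L)\le C|L'\setminus L|\qquad(L\subset L'\text{ both }R\text{-bounded}).\tag{2.1}$$

Let K be centered and let 0 ∈ int L, with L not necessarily centered. Put f = log(h_L/h_K) and H(t) = log v(K_t). The function H is concave [LSX]; this also follows from (3.6) by approximation. Define

$$\beta(K,L)=2H(\tfrac12)-H(0)-H(1),\qquad \delta(K,L)=n\int f\,d\bar V_K-H(1)+H(0).$$

We have H(t) ≤ log|K_t|, with equality at 0. Aleksandrov's lemma thus gives H′(0+) ≤ n∫f dV̄_K. Together with concavity and the bound $h_{K_s}\le h_Ke^{sf}$, this gives, for 0 ≤ s ≤ 1,

$$0\le\beta(K,L)\le\delta(K,L),\qquad \delta(K,K_s)\le\delta(K,L),\qquad\beta(K,K_s)\le\beta(K,L).\tag{2.2}$$

For the last inequality, note that 2H(s/2) − H(0) − H(s) is nondecreasing in s.

The deficit β is unchanged by dilating L. Moreover δ(K,TL) = δ(K,L) for T ∈ G, because in standard position V̄_K is carried by the Eᵢ and gives Eᵢ mass (dim Eᵢ)/n.

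## 3. The second variation

In §§3–5 we fix a polytope

$$P=\{x: p_i\cdot x\le1\ \ \forall i\},\qquad B\subset P\subset RB,$$

and real numbers fᵢ. The pᵢ are finitely many distinct vectors, and redundant inequalities are allowed. Write sᵢ = pᵢ·x.

Fix a smooth convex function ϑ that vanishes on (−∞,0] and has ϑ″ equal to a large absolute constant on [1,∞). The constant is chosen in Lemma 5. For small η > 0 put

$$\theta(s)=\vartheta\Big(\frac{s-1}\eta\Big)+\eta s^2,\qquad H_\eta(t)=\min_\xi\log\int\exp\Big(\xi\cdot x-\sum_i\theta(e^{-tf_i}s_i)\Big)dx .$$

As η → 0, dominated convergence and convexity in ξ give

$$H_\eta(t)\to\log v(\{x:s_i\le e^{tf_i}\ \forall i\}),$$

and the minimizers converge as well.

Let U = Σθ(sᵢ). Let μ = e^{−V}dx be the probability measure with V = U − ξ·x + const, where ξ is the minimizer at t = 0. It is centered. We write 𝔼 for its expectation.

We always take η small depending on the pᵢ. **The constants C do not depend on the pᵢ or on their number.** In particular, |∇V| and |D²V| are at most C on P. The density of μ lies between c and C on the convex set

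$$\Omega=\{x\in2P:\ U(x)\le\vartheta(3)+1\}\supset P .$$

Put Q_η = −H_η″(0). Differentiation gives

$$Q_\eta=\sum_if_i^2\,\mathbb E\big[s_i\theta'(s_i)+s_i^2\theta''(s_i)\big]-\mathbb E F^2,\tag{3.1}$$

where F is the component of Σfᵢsᵢθ′(sᵢ) orthogonal to the affine functions in L²(μ). Adding one constant to all the fᵢ does not change Q_η, and neither does dilating P.

We use two results from [LSX, Lemmas 3.1 and 3.2], which build on [CK, Kl, O]. They hold for any centered probability measure e^{−V}dx with V smooth and uniformly convex.

**(M1)** There is a smooth convex φ whose Hessian is bounded and positive definite, and whose gradient is a diffeomorphism of ℝⁿ pushing e^{−φ(z)}dz to μ.

Write x = ∇φ(z), ψ = φ*, and τ = D²φ(z) = (D²ψ(x))⁻¹. Translate φ so that ∇φ(0) = 0. Derivatives of φ are taken in z, and all other derivatives in x unless indicated. Put

$$\nabla^*Y=\nabla V\cdot Y-\operatorname{div}Y,\qquad Aw=x\cdot\nabla w-\tau:D^2w,\qquad\Gamma(w)=\nabla w\cdot\tau\nabla w .$$

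**(M2)** The functions A(A−1)χ, with χ smooth and compactly supported, form a dense subspace of the orthogonal complement of the affine functions in L²(μ).

Let ‖·‖ be the pointwise tensor norm of the metric D²ψ. Thus ‖b‖² = b·τ⁻¹b for vectors and ‖p‖² = p·τp for covectors. Euclidean norms are written |·|. Tensor contractions below are evaluated in linear coordinates in which τ = I at the point considered.

Differentiating log det D²φ = V(∇φ) − φ once gives ∇\*τ = x, row by row. Hence A = ∇\*(τ∇), and in z-coordinates A = ∇V·∇_z − τ⁻¹:D²_z. Differentiating twice gives

$$A\tau_{ab}=\tau_{ab}-\sum_{j,k}\varphi_{ajk}\varphi_{bjk}-(\tau D^2V\tau)_{ab}.\tag{3.2}$$

Given χ as in (M2), put M = τD²χ and Y = ∇\*(Mτ). Then

$$Y_a=(Mx)_a-\sum_{j,k}\tau_{jk}\partial_kM_{aj},\qquad\text{so}\qquad\|Y-Mx\|\le\sqrt n\,\|DM\|.\tag{3.3}$$

Expanding (3.3) shows that Y = τ∇(A−1)χ. Hence ∇\*Y = A(A−1)χ. Also Y is a gradient in z, so DY is self-adjoint for the metric, as is M. Integration by parts gives

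$$\mathbb E(\nabla^*Y)^2=\mathbb E\big[D^2V(Y,Y)+\|DY\|^2\big].$$

At a given point take M diagonal, with entries m_j. Abbreviate $T=\chi_{kaj}$ and $\Phi=\varphi_{kaj}$, so that $\partial_kM_{aj}=T+\Phi m_j$. Unlabelled sums run over k, a, j. Differentiating (3.3) gives

$$\partial_lY_a-M_{al}=\nabla^*(\tau\,\partial_lM_{a\,\cdot})-\sum_{j,k}\partial_l\tau_{jk}\,\partial_kM_{aj}.$$

Multiply by $M_{la}$, sum, and integrate by parts:

$$\mathbb E\operatorname{tr}\big((DY-M)M\big)=\mathbb E\sum(T+\Phi m_j)\big[(T+\Phi m_a)-\Phi m_a\big]=\mathbb E\sum(T+\Phi m_j)T.\tag{3.4}$$

Next, test (3.2) against D²χ τ D²χ:

$$\sum_i\mathbb E\,\theta''(s_i)\|M^Tp_i\|^2=\mathbb E\Big[\|M\|^2-\sum\big(2T\Phi m_j+\Phi^2m_j^2+\Phi^2m_am_j\big)\Big].$$

Combine this with (3.4) and use the symmetry of T and Φ. The result is

$$\mathbb E\|DY\|^2=\sum_i\mathbb E\,\theta''(s_i)\|M^Tp_i\|^2+\mathbb E\Big[\|DY-M\|^2+\tfrac12\|DM\|^2+\tfrac32\sum\Big(T+\Phi\tfrac{m_k+m_a+m_j}3\Big)^2\Big].\tag{3.5}$$

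Integration by parts also gives 𝔼 sᵢθ′(sᵢ) = 𝔼 θ″(sᵢ)‖pᵢ‖² and

$$\mathbb E[F\,\nabla^*Y]=\sum_if_i\,\mathbb E\,\theta''(s_i)\big[s_i\,p_i\cdot Y+p_i\cdot M\tau p_i\big].$$

Expanding 𝔼(F − ∇\*Y)², we conclude that

$$\begin{aligned}Q_\eta+\mathbb E(F-\nabla^*Y)^2\ \ge\ &\sum_i\mathbb E\,\theta''(s_i)\big[(p_i\cdot Y-f_is_i)^2+\|M^Tp_i-f_ip_i\|^2\big]\\&+\mathbb E\big[\|DY-M\|^2+\tfrac12\|DM\|^2\big].\end{aligned}\tag{3.6}$$

In particular Q_η ≥ 0, by (M2).

## 4. Uniform boundary estimates

**Lemma 5.** We have ‖pᵢ‖² ≤ 2(1+3η−sᵢ) wherever sᵢ ≤ 1+2η. Consequently

$$\|p\|^2\le2(1+3\eta-p\cdot x)\qquad(x\in P,\ p\in P^\circ),$$

and τ ≤ CI on P.

*Proof.* Fix a smooth function ℓ: ℝ → [1/2,∞) with ℓ(t) = 3−t for t ≤ 2 and ℓ constant for t ≥ 3. Put l(s) = ηℓ((s−1)/η), s = sᵢ and w = ‖pᵢ‖².

Equation (3.2) and Cauchy–Schwarz give A log w ≤ 1 − θ″(s)w. Therefore

$$A\log(w/l)\le1-s\,l'/l-w\big(\theta''-(\log l)''\big).$$

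Suppose w > 2l at some point. If s ≤ 1+2η, the right side is at most (1+3η)/l − w/l² < 0. If s ≥ 1+2η, it is at most 1 + (C₀ − ϑ″)/η for an absolute constant C₀. This is negative once the constant defining ϑ is large enough.

The function g = (log(w/2l))₊ is bounded, by (M1). For a cutoff ζ,

$$\mathbb E[\zeta^2g\,A\log(w/l)]\ge-\mathbb E[g^2\Gamma(\zeta)].$$

Since τ is bounded, the right side tends to zero along standard expanding cutoffs. The factor A log(w/l) is negative wherever g > 0. Hence g = 0.

The remaining assertions follow from convexity in p and from R⁻¹B ⊂ P° = conv{pᵢ}. ∎

**Lemma 6.** For 0 < d ≤ 1 we have |∇ψ| ≤ C log(2/d) on (1−d)Ω. Also ψ − ψ(0) ≤ C on Ω.

*Proof.* We start with a coercivity estimate of the kind used in [FR, LSX]. We have x·z ≥ φ(z) − φ(0) ≥ 0 and 𝔼 x·z = n. For each z′, convexity gives

$$\varphi(z')-\varphi(0)\ge\mathbb E\big[(x\cdot z')_+-x\cdot z\big]\ge c|z'|-n.$$

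Thus 𝔼|z| ≤ C. The law of z = ∇ψ(x) is log-concave, so Borell's lemma gives μ(|∇ψ| ≥ t) ≤ Ce^{−ct}.

Let x₀ ∈ (1−d)Ω and write ∇ψ(x₀) = ae, with |e| = 1 and a ≥ 0. The ball of radius d/4 about x₀ + de/2 lies in Ω. On this ball, monotonicity of ∇ψ gives |∇ψ| ≥ a/3. Hence cdⁿ ≤ Ce^{−ca}, which is the first assertion. Integration along rays gives the second. ∎

The next lemma is a Pogorelov-type estimate with a barrier built from the polar body. We need its exponent to be less than 2.

**Lemma 7.** For η ≤ d ≤ 1 we have $D^2\psi\le Cd^{-3/2}I$ on (1−d)P.

*Proof.* Fix a Euclidean unit vector b. Differentiating log det D²ψ = x·∇ψ − ψ − V gives

$$A\psi_b=V_b,\qquad A\psi_{bb}=V_{bb}-\psi_{bb}-\|D^2\psi_b\|^2 .$$

Moreover $\Gamma(\psi_b)=\psi_{bb}$ and $\Gamma(\psi_{bb})\le\psi_{bb}\|D^2\psi_b\|^2$. By Lemma 5, $\psi_{bb}\ge c$ on P. So on P,

$$A\log\psi_{bb}\le C,\qquad A(\psi_b^2)\le C|\psi_b|-2\psi_{bb}.$$

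Put ρ = 1 − d/2. On the interior of ρP define

$$l_p=\rho-p\cdot x,\quad\lambda=\min_{p\in P^\circ}l_p,\quad j(l)=\frac1l+\frac d{l^2},\quad J=j(\lambda),\quad w=\int_{P^\circ}j(l_p)^{5n}dp .$$

If p₀ attains the minimum, then l_p ≤ Cλ on p₀ + λ(P°−p₀) ⊂ P°. Since 1/J ≤ λ ≤ 1, we get

$$cJ^{4n}\le w\le CJ^{5n}.$$

Lemma 5 gives ‖p‖² ≤ 2l_p + 7d. Also |j′| ≤ 2j/l and |j″| ≤ 6j/l². Hence

$$-A\big(j(l_p)^{5n}\big)\le Cj(l_p)^{5n}\Big(\frac{\|p\|^2}{l_p^2}+\frac1{l_p}\Big)\le CJ\,j(l_p)^{5n},$$

and so −A log w ≤ −Aw/w ≤ CJ.

By Lemma 6, choose Λ = C log(2/d) with Λ ≥ 1 + |∇ψ| on ρP. The function

$$\Psi=\log\psi_{bb}+\frac{\psi_b^2}{\Lambda^2}-\frac{\log w}{4n}$$

tends to −∞ at the boundary of ρP. At its maximum,

$$0\le A\Psi\le CJ-2\psi_{bb}/\Lambda^2 .$$

Since $w^{1/4n}\ge cJ$, it follows that $\max e^\Psi\le C\Lambda^2$. Therefore $\psi_{bb}\le C\Lambda^2J^{5/4}$ throughout the interior of ρP. On (1−d)P we have J ≤ 6/d, and the lemma follows. ∎

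Tangential second derivatives are much smaller on average. Write dy for surface measure on ∂P. For y in the facet Fᵢ = P ∩ {sᵢ = 1}, let γ(r,y) be the Euclidean trace of D²ψ(ry) restricted to pᵢ^⊥.

**Lemma 8.** For 1/4 ≤ r < 1,

$$\int_{\partial P}\gamma(r,y)\,dy\le C\log\frac2{1-r}.$$

*Proof.* On each facet, r²γ is the Laplacian of y ↦ ψ(ry). Apply the divergence theorem facet by facet. At a ridge, the sum of the two outward conormals has length at most the angle between the two facet normals. Thus the integral is at most

$$C\sup_{rP}|\nabla\psi|\sum_{\text{ridges}}(\text{angle})\cdot\mathcal H^{n-2}(\text{ridge}).$$

The sum is 2π times the (n−2)-th intrinsic volume of P. It is at most C, by monotonicity of intrinsic volumes. Now use Lemma 6. ∎

## 5. Facet normals are almost eigenvectors

Write f(u) = fᵢ when u is the unit normal of a facet Fᵢ. Define

$$\Sigma=\int u\otimes u\,dS_P,\qquad N^T=\Big(\int f(u)\,u\otimes u\,dS_P\Big)\Sigma^{-1}.\tag{5.1}$$

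Cauchy's projection formula gives cI ≤ Σ ≤ CI. Hence N is conjugate to a symmetric matrix by a matrix with condition number at most C.

**Proposition 9.** Let $Q=\liminf_{\eta\to0}Q_\eta$. Then

$$\int|N^Tu-f(u)u|\,dS_P(u)\le C\sqrt Q,\tag{5.2}$$

$$\int(f-a)^2dS_P\le C\big(Q+|N-aI|^2\big)\qquad(a\in\mathbb R).\tag{5.3}$$

*Proof.* By (M2), choose χ so that the left side of (3.6) is at most ε² := Q_η + η. Below, o(1) refers to η → 0. We use polar coordinates x = ry with y ∈ ∂P. On the part of Ω where r ≥ 1/4, the measure μ is comparable to dr dy.

*Step 1: the interior.* On P/2 the metric is uniformly equivalent to the Euclidean one, by Lemmas 5 and 7. Let N₀ be the average of M over P/2. The Poincaré inequality, (3.6) and (3.3) give

$$\int_{P/2}\big(|M-N_0|^2+|Y-N_0x|^2\big)dx\le C\varepsilon^2.\tag{5.4}$$

The Brascamp–Lieb inequality for e^{−φ} reads Var_μ w ≤ 𝔼Γ(w). Since ‖M‖² = tr M², we have Γ(‖M‖) ≤ ‖DM‖². Thus Var_μ‖M‖ ≤ 2ε². Together with (5.4), this gives

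$$\mathbb E\|M\|^2\le C(|N_0|^2+\varepsilon^2).\tag{5.5}$$

*Step 2: tangential components.* Let πᵢ be the orthogonal projection onto pᵢ^⊥. For y ∈ Fᵢ and 1/4 ≤ r ≤ 1−η, put

$$\omega(r,y)=\pi_iM(ry)^Tp_i,\qquad d=1-r.$$

At the point ry, Lemmas 5 and 7 give ‖pᵢ‖² ≤ 8d and ‖y‖² ≤ Cd^{−3/2}. Therefore

$$|\partial_r\omega|\le Cd^{-1/4}\gamma^{1/2}\|DM\|,\qquad|\omega|\le C(d\gamma)^{1/2}\|M\| .$$

The first bound, Cauchy–Schwarz and Lemma 8 give

$$\iint|\partial_r\omega|\,dr\,dy\le C\varepsilon\Big(\int_0^1t^{-1/2}\log\frac2t\,dt\Big)^{1/2}\le C\varepsilon .$$

Let m = min_r ∫|ω(r,y)| dy. The second bound gives, for every r in this range,

$$m^2\le C\,d\log(2/d)\int\|M(ry)\|^2dy.$$

Dividing by d log(2/d) and integrating in r, we get

$$m^2\int_\eta^{3/4}\frac{dt}{t\log(2/t)}\le C\,\mathbb E\|M\|^2 .$$

The integral on the left diverges as η → 0. By (5.5), m ≤ o(1)(|N₀| + ε).

For every r we have ∫|ω(r,y)| dy ≤ m + Cε. Average over r ∈ [1/4,1/2] and use (5.4):

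$$\sum_i|F_i|\,|\pi_iN_0^Tp_i|\le C\varepsilon+o(1)|N_0|.\tag{5.6}$$

*Step 3: the radial component.* Let

$$F_i^\eta=\{y\in F_i:(1+3\eta)\,p_j\cdot y\le1\ \text{ for all }j\ne i\}.$$

For small η, this set has at least half the area of Fᵢ. If y lies in it, then ry ∈ Ω for 0 ≤ r ≤ 1+3η. Put w(r,y) = pᵢ·Y(ry)/r. Then

$$\partial_rw=r^{-2}\,p_i\cdot\big[(DY-M)x+(Mx-Y)\big].$$

By Lemma 5 and (3.3), for 1/4 ≤ r ≤ 1+2η,

$$|\partial_rw|\le C(1+3\eta-r)^{1/2}\big(\|DY-M\|\,\|y\|+\|DM\|\big).$$

Taylor's formula, ∇ψ(0) = 0 and Lemma 6 give

$$\int_0^{1+3\eta}(1+3\eta-r)\,y\cdot D^2\psi(ry)y\,dr=\psi((1+3\eta)y)-\psi(0)\le C .$$

Cauchy–Schwarz and (3.6) now yield

$$\sum_i\int_{F_i^\eta}\int_{1/4}^{1+2\eta}|\partial_rw|\,dr\,dy\le C\varepsilon .$$

For r ∈ [1+η,1+2η] we have θ″(r) ≥ η⁻². So (3.6) also gives

$$\sum_i\int_{F_i^\eta}\frac1\eta\int_{1+\eta}^{1+2\eta}(w-f_i)^2\,dr\,dy\le C\eta\varepsilon^2 .$$

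On r ∈ [1/4,1/2], estimate (5.4) bounds w − pᵢ·N₀y by Cε in L². Comparing these two ranges of r, we obtain

$$\sum_i\int_{F_i^\eta}|p_i\cdot N_0y-f_i|\,dy\le C\varepsilon.\tag{5.7}$$

*Step 4: conclusion.* Every vector q satisfies |q| ≤ C(|πᵢq| + |q·y|) for y ∈ Fᵢ. Apply this to q = N₀ᵀpᵢ − fᵢpᵢ. Since 1/R ≤ |pᵢ| ≤ 1 on facets, (5.6) and (5.7) give

$$\int|N_0^Tu-f(u)u|\,dS_P\le C\varepsilon+o(1)|N_0|.$$

By (5.1), |N−N₀| obeys the same bound. In particular |N₀| ≤ 2|N| + Cε for small η. The matrix N does not depend on η, so (5.2) follows.

For (5.3), we may assume a = 0, by subtracting a from f. From (3.5), (3.6) and (5.5),

$$\sum_if_i^2\,\mathbb E\,\theta''(s_i)\|p_i\|^2\le2\varepsilon^2+2\,\mathbb E\|DY\|^2\le C(\varepsilon^2+|N|^2).$$

Finally, 𝔼 θ″(sᵢ)‖pᵢ‖² = 𝔼 sᵢθ′(sᵢ) ≥ c|Fᵢ|. Indeed, the last integrand is nonnegative, and it is at least c/η on the layer 1+η ≤ r ≤ 1+2η over $F_i^\eta$. ∎

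By dilation, Proposition 9 holds for every R-bounded polytope.

## 6. Two geometric lemmas

**Lemma 10.** Let P be an R-bounded polytope. Let Π₁,…,Π_k be the projections of a direct sum decomposition of ℝⁿ, with |Π_j| ≤ R. Suppose that for every j,

$$\int\min\big(|\Pi_j^Tu|,\,|u-\Pi_j^Tu|\big)\,dS_P\le\sigma .$$

Then there is a C-bounded body Z = ⊕Z_j, with Z_j ⊂ ran Π_j, such that |P△Z| ≤ Cσ.

*Proof.* Let o range over a small ball cB. Fix Π = Π_j, and vectors a ∈ ran Π and b ∈ ker Π of length at most C. Suppose that

$$1_P(o+a+b)\ne1_P(o+a)\,1_P(o+b).\tag{6.1}$$

We claim that one of the following holds:

- the segment [o+a, o+a+b] meets a facet with |Πᵀu| ≥ c;
- the segment [o+b, o+a+b] meets a facet with |u−Πᵀu| ≥ c.

Write the facet inequalities as q·(x−o) ≤ 1, where c ≤ |q| ≤ C.

First suppose o+a+b ∈ P and, say, o+a ∉ P. The segment from the first point to the second leaves P through a facet with q·a > 1. This gives the first alternative.

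Otherwise o+a and o+b lie in P, while o+a+b does not. The two segments leave P at points o+a+tb and o+sa+b, with s,t ∈ [0,1). By symmetry assume t ≤ s. For a facet containing the first point,

$$q\cdot a+t\,q\cdot b=1\ge s\,q\cdot a+q\cdot b,\qquad\text{so}\qquad(1-t)\,q\cdot b\le(1-s)\,q\cdot a .$$

If q·a < 1/2, the equality forces q·b > 1/2, which contradicts the last inequality. So q·a ≥ 1/2, and the claim is proved.

For fixed a and b, the set of o for which the first segment meets a given facet F has volume at most |F||u·b|. On the facets in the first alternative,

$$|u\cdot b|\le C|u-\Pi^Tu|\le C\min(|\Pi^Tu|,|u-\Pi^Tu|).$$

The second alternative is symmetric. Thus (6.1) holds only for o in a set of volume at most Cσ.

Now fix w with |w| ≤ 2nR. Apply this bound with a = Π_jw and b = Σ_{l>j}Π_lw, for each j. Outside a set of o of volume Cσ,

$$1_P(o+w)=\prod_j1_P(o+\Pi_jw).$$

For |w| > 2nR both sides vanish. By Fubini, Z = o + ⊕((P−o) ∩ ran Π_j) satisfies |P△Z| ≤ Cσ for some o. It is C-bounded if the ball cB is small enough. ∎

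Let 𝔤 be the space of matrices that are scalar on each Eᵢ.

**Lemma 11.** Let K be in standard position. Suppose Z ⊂ RB splits along a projection Π with |Π| ≤ R, and |K△Z| ≤ σ. If σ ≤ cκ\_\*(K), then Π is within Cσ of a projection in 𝔤. In all cases,

$$\operatorname{dist}(\Pi,\mathfrak g)\le C\sigma/\kappa_*(K).$$

*Proof.* It suffices to prove the first assertion. The argument is a quantitative form of the Darmois–Skitovich principle.

Let Cov_Z(ξ) be the covariance matrix of the density proportional to e^{ξ·x}1_Z. Under this density Πx and (I−Π)x are independent, so Π Cov_Z(ξ) is symmetric. Therefore Π Cov_K(ξ) is symmetric up to O(σ) for |ξ| ≤ t₀, where t₀ = t₀(n) is chosen below.

The matrix Cov_K(ξ) is block diagonal, with blocks Covᵢ(ξᵢ). For i ≠ j we get

$$\Pi_{ij}\operatorname{Cov}_j(\xi_j)=\operatorname{Cov}_i(\xi_i)\,\Pi_{ji}^T+O(\sigma).$$

Taking ξᵢ = 0 and subtracting the case ξ_j = 0 gives

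$$\Pi_{ij}\big(\operatorname{Cov}_j(0)-\operatorname{Cov}_j(\xi_j)\big)=O(\sigma).$$

For a unit vector e ∈ E_j, we have e·Cov_j(0)e ≥ c. On the other hand,

$$\int_0^{t_0}e\cdot\operatorname{Cov}_j(te)e\,dt\le2n,$$

because the integrand is the derivative of the tilted mean of e·x. For t₀ large, some t ≤ t₀ therefore satisfies e·(Cov_j(0) − Cov_j(te))e ≥ c/2. Choosing e along each row of $\Pi_{ij}$ shows that $\Pi_{ij}=O(\sigma)$.

It follows that $\Pi_{ii}^2-\Pi_{ii}=O(\sigma)$. The Riesz projection Π′ᵢ of $\Pi_{ii}$ for its eigenvalues near 1 is then within Cσ of $\Pi_{ii}$. Put Π′ = ⊕Π′ᵢ and

$$S=\Pi'\Pi+(I-\Pi')(I-\Pi)=I+O(\sigma).$$

Since SΠ = Π′S, the body SZ splits along Π′. Also |K△SZ| ≤ Cσ.

Every slice of SZ parallel to Eᵢ splits along Π′ᵢ. By Fubini, one such slice is within Cσ of K⁽ⁱ⁾ in measure. If Π′ᵢ were neither 0 nor I, we would get κ(K⁽ⁱ⁾) ≤ Cσ, which is excluded for small c. Hence Π′ ∈ 𝔤. ∎

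## 7. Proofs of the main results

**Proposition 12.** Let K be in standard position and let L be R-bounded. Suppose β(K,L) ≤ ε², with 0 < ε ≤ 1. Put f = log(h_L/h_K). Then there are t ∈ [1/4,3/4] and a polytope P with $K_t\subset P\subset e^{\varepsilon^2/n}K_t$ for which the matrix N of (5.1) has the following properties.

(i) |N| ≤ C, and (5.2) and (5.3) hold with ε² in place of Q.

(ii) $|K\triangle e^{-tN}P|+|L\triangle e^{(1-t)N}P|\le C\varepsilon$.

(iii) Write N = λ₁I + Σγ_kΠ_k, where λ₁ < λ₂ < ⋯ are the distinct eigenvalues, γ_k = λ_{k+1} − λ_k, and Π_k is the spectral projection for the eigenvalues above λ_k. Then K is within Cε/γ_k in measure of a C-bounded body that splits along Π_k.

*Proof.* (i) Choose a finite net of directions uᵢ so fine that the polytopes

$$P_t=\{x:u_i\cdot x\le h_K(u_i)e^{tf(u_i)}\ \forall i\}$$

satisfy $P_t\subset e^{\varepsilon^2/n}K_t$ for all t ∈ [0,1]. Then H(t) ≤ log v(P_t) ≤ H(t) + ε². The corresponding concave functions H_η satisfy

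$$\int_0^1\min(t,1-t)\,(-H_\eta''(t))\,dt=2H_\eta(\tfrac12)-H_\eta(0)-H_\eta(1).$$

The limit of the right side is at most 3ε². By Fatou's lemma, some t ∈ [1/4,3/4] has liminf(−H_η″(t)) ≤ 24ε². Apply Proposition 9 to P = P_t. The bound on N follows from |f| ≤ C.

(ii) Let (X,a) be (K,−t) or (L,1−t). Put T = e^{aN} and P′ = TP. For a facet normal u of P,

$$h_X(u)=e^{af(u)}h_P(u),\qquad T^{-T}u=e^{-af(u)}u+O\big(|N^Tu-f(u)u|\big).$$

Since h_X is homogeneous and Lipschitz, (5.2) gives

$$\int|h_X-h_{P'}|\,dS_{P'}=\det T\int|h_X(T^{-T}u)-h_P(u)|\,dS_P\le C\varepsilon .$$

Let Z = conv(X ∪ P′). Minkowski's first inequality yields

$$\Big(\frac{|Z|}{|P'|}\Big)^{1/n}\le\frac1{n|P'|}\int\max(h_X,h_{P'})\,dS_{P'}\le1+C\varepsilon .$$

Thus |Z∖P′| ≤ Cε. By (2.1), the number e_X = log v(P′) − log v(X) is at least −Cε. On the other hand,

$$(1-t)e_K+te_L=\log v(P)-(1-t)H(0)-tH(1)\le\varepsilon^2+\beta(K,L)\le2\varepsilon^2,$$

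by concavity of H. So both e_K and e_L are at most Cε. Hence v(Z) − v(X) ≤ Cε, and (2.1) gives |Z∖X| ≤ Cε. This proves (ii).

(iii) Every real number is at distance at least γ_k/2 from one of the two groups of eigenvalues separated by the k-th gap. Therefore

$$\min\big(|\Pi_k^Tu|,|u-\Pi_k^Tu|\big)\le C\gamma_k^{-1}|N^Tu-f(u)u|.\tag{7.1}$$

Apply Lemma 10 to Π_k and I−Π_k. Then apply e^{−tN}, which commutes with Π_k, and use (ii) and γ_k ≤ C. ∎

**Proof of Theorems 1 and 2(a).** Put K in standard position. We first show that

$$\beta(K,L)\ge c\,\kappa_*(K)^2\alpha(K,L)^2\qquad\text{for }R\text{-bounded }L.\tag{7.2}$$

Since α ≤ 1, we may assume β ≤ κ\_\*². Take any ε > 0 with β ≤ ε² ≤ κ\_\*². Proposition 12(iii) and Lemma 11 give

$$\operatorname{dist}(\gamma_k\Pi_k,\mathfrak g)\le C\varepsilon/\kappa_* .$$

So |N−N′| ≤ Cε/κ\_\* for some N′ ∈ 𝔤. By Proposition 12(ii), |K△e^{−N}L| ≤ Cε. Hence |K△e^{−N′}L| ≤ Cε/κ\_\*. Since e^{−N′} ∈ G, this proves (7.2).

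To remove the boundedness assumption, put

$$D(L)=\inf_{T\in G}\max_{S^{n-1}}|\log(h_{TL}/h_K)| .$$

This function is continuous, because max|log(h_L/h_{L′})| is a linearly invariant metric.

Suppose D(L) ≤ 1. Then some TL with T ∈ G is ne²-bounded. Both δ and α are G-invariant, so (2.2) and (7.2) give δ ≥ cₙκ\_\*²α².

Suppose D(L) > 1. Choose s ∈ (0,1) with D(K_s) = 1. Closeness to K in measure implies Hausdorff closeness, uniformly for B ⊂ K ⊂ nB. Hence α(K,K_s) ≥ cₙ. By (2.2) and the previous case,

$$\delta(K,L)\ge\delta(K,K_s)\ge c_n\kappa_*^2\ge c_n\kappa_*^2\,\alpha(K,L)^2.$$

For centered L, the left side of Theorem 1 is δ/n. This proves Theorem 1.

For Theorem 2(a) we may assume K is indecomposable. Then G consists of dilations and preserves β. The same two cases give β ≥ cₙκ(K)²α² for every L. In the normalization |K| = |L| = 1, concavity gives

$$\log|K_\lambda|\ge H(\lambda)\ge\min(\lambda,1-\lambda)\,\beta .$$

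Finally, |K△L| ≤ |K△aL| + |aⁿ−1| ≤ 2|K△aL| for every a > 0. ∎

**Proof of Theorem 2(b).** Let ε² = 2 log|K_{1/2}| ≥ β. If ε = 0, then (K,L) is an equality pair by [LSX]. If ε > 1, the claim is trivial. Otherwise put K in standard position, apply the same linear map to L, and use Proposition 12.

Group the eigenvalues of N by cutting at every gap of size at least √ε. Replacing the eigenvalues in each group by one of them gives a matrix N′ = N + O(√ε). Estimate (7.1) holds for the projection of each group, with √ε in place of γ_k. Lemma 10 provides a direct sum Z along these groups with |P△Z| ≤ C√ε.

Let K′ be the centered translate of e^{−tN′}Z. By Proposition 12(ii), the translation is O(√ε) and |K△K′| ≤ C√ε. Then L′ = e^{N′}K′ satisfies |L△L′| ≤ C√ε, and (K′,L′) is an equality pair. ∎

**Proof of Theorem 3.** Put K in standard position, and call the left side q. For small s > 0, the function $h_Ke^{sf}$ is the support function of a symmetric body L, and β(K,L) = s²(q/4 + o(1)).

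Apply Proposition 12 with ε² = β(K,L) + s³. Part (iii) gives κ(K) ≤ Cε/γ_k for each k. Hence |N−λ₁I| ≤ Cε/κ(K). Estimate (5.3), applied to sf, then gives

$$\min_a\int(f-a)^2dS_P\le C\,\frac{q+o(1)}{\kappa(K)^2}.$$

As s → 0 we have P → K, so S_P → S_K weakly. Since V̄_K ≤ CS_K, the theorem follows. ∎

**Proof of Corollary 4.** The function f = log(h_L/h_K) is 2R²-Lipschitz on the sphere. Hence

$$\delta(K,L)\le\delta(K,L)+\delta(L,K)=n\int f\,d(\bar V_K-\bar V_L)\le2nR^2\,W_1(\bar V_K,\bar V_L).$$

Apply Theorem 1. ∎

## 8. Optimality of the exponents

For small s and t, let $F_{s,t}$ be the centered translate of the truncated cone

$$\{(x,y)\in\mathbb R^{n-1}\times\mathbb R:\ |x|\le1+sy,\ |y|\le e^t\}.$$

Put $K=F_{s,0}$ and $L=F_{s,t}$.

**Both deficits are O(s²t²).** Each body is defined by upper bounds on |x|−sy, y and −y, and these three bounds are analytic in (s,t). So δ(K,L) is analytic near (0,0). It is nonnegative and vanishes on both axes. It therefore vanishes to second order on each axis and is divisible by s²t².

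The body $K_{1/2}$ lies in the truncated cone F′ defined by the geometric means of the three bounds. The same argument applies to log(|F′|/√(|K||L|)).

**We have κ(K) ≥ c|s|.** Suppose Z splits along a nontrivial projection Π, and σ = |K△Z| ≤ |s|. Then Z is C-bounded and lies within C|s| in measure of the cylinder $F_{0,0}$. By Lemma 11, after exchanging Π and I−Π if necessary, Π is within C|s| of the coordinate projection onto ℝⁿ⁻¹.

The covariance of |ΠX|² and eₙ·(I−Π)X vanishes for X uniform on Z. It is therefore O(σ) for X uniform on K. All third moments of K are O(s), so this covariance equals

$$\operatorname{Cov}_K(|x|^2,y)+O(s^2)=\frac{2(n-1)}{3(n+1)}\,s+O(s^2).$$

Hence σ ≥ c|s|.

**We have α(K,L) ≥ c|t| for s ≠ 0.** Here G consists of dilations. The ratio 𝔼y²/𝔼|x|², taken for the uniform measure on a body, is dilation invariant. It is Lipschitz in the symmetric difference near the cylinder. Along $F_{s,t}$ it is smooth, with nonzero t-derivative at (0,0). This gives the claim.

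Thus both deficits are at most Cκ(K)²α(K,L)² on this two-parameter family, for s ≠ 0. Letting s or t tend to zero separately shows that neither exponent 2 in Theorem 1 or Theorem 2(a) can be lowered.

Finally take s = t, so that the deficit is O(s⁴). In any equality pair (K′,L′), either K′ is decomposable or L′ is a dilate of K′. In both cases the bounds above give |K△K′| + |L△L′| ≥ c|s|. So the exponent 1/4 in Theorem 2(b) cannot be raised.
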